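\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}
\def\hh{\mathbf{h}}
\def\Pss{\mathcal{P}^{\mathrm{ss}}}
\def\piss{\tilde{\pi}^{\mathrm{ss}}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Gal{\operatorname{Gal}}
\def\Num{\operatorname{Num}}
\def\leg#1#2{\left(\frac{#1}{#2}\right)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Elliptic curves with every Frobenius field]{Elliptic Curves with Every Frobenius Field, and Supersingular Primes with Prescribed Complex Multiplication}
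\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count primes at which a non-CM elliptic curve over $\Q$ acquires complex multiplication by a given imaginary quadratic field $K$. For an explicit two-parameter family of curves, we show that every $K$ is the Frobenius field at $\gg\log x/\log\log x$ primes $p\le x$. Up to twist and isogeny, the family contains all curves treated in a recent theorem of Wang. For more than $96\%$ of all elliptic curves, including every non-CM curve of negative discriminant, the same bound holds for at least one $K$. Finally, using the recent zero-free half-plane for Dirichlet $L$-functions, we show that for every non-CM curve, every $K$ and all large $x$, at least $\exp(c\log\log x/\log\log\log x)$ supersingular primes $p\le x$ are inert in $K$.
\end{abstract}
\maketitle

\section{Introduction}

Fix an elliptic curve $E/\Q$ without complex multiplication, with conductor $N_E$, discriminant $\Delta_E$ and $j$-invariant $j_E$. Let $K$ be an imaginary quadratic field of discriminant $d$. For $p\nmid N_E$, write $E_p$ for the reduction of $E$ and $a_p(E)$ for its trace of Frobenius. Apart from primes dividing $d$, the field $K$ embeds in $\End_{\overline{\F}_p}(E_p)\otimes\Q$ in exactly two situations. Either $E_p$ is ordinary and its Frobenius field $\Q(\sqrt{a_p(E)^2-4p})$ is $K$, or $p$ lies in the set $\Pss(E,K)$ of supersingular primes that are inert in $K$. Accordingly, put
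\begin{align*}
\pi_E(x,K)&:=\#\{p\le x: p\nmid N_E,\ \Q(\sqrt{a_p(E)^2-4p})=K\},\\
\piss_E(x,K)&:=\#\{p\le x: p\in\Pss(E,K)\}.
\end{align*}

\begin{conjecture}[Lang--Trotter \cite{LT}]\label{conj:LT}
For every $K$ there is $C(E,K)>0$ such that $\pi_E(x,K)\sim C(E,K)\sqrt{x}/\log x$. In particular, every imaginary quadratic field is the Frobenius field of $E$ at infinitely many primes.
\end{conjecture}

Wang \cite[Theorem 1.1]{Wang} proved the following dichotomy. Suppose that $d\equiv1\pmod 8$, that the numerator of $j_E$ is even, and that $E$ has Kodaira type $\mathrm{I}_0^*$ at each odd prime of bad reduction. Then $\pi_E(x,K)\gg\log x/(\log\log x)^3$, or $\Pss(E,K)$ is infinite. Which alternative holds was left undecided.

Our first theorem removes both the alternative and the condition on $K$, and sharpens the bound. It proves the last assertion of Conjecture \ref{conj:LT} for infinitely many $j$-invariants.

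\begin{theorem}\label{thm:all}
Let $a,b$ be odd integers with $a^2<2b$, and let
\[
E: y^2=x(x^2+2ax+2b).
\]
Then $E$ is non-CM, and for every imaginary quadratic field $K$,
\begin{equation}\label{eq:main}
\pi_E(x,K)\gg_{E,K}\frac{\log x}{\log\log x}\qquad\text{for all sufficiently large $x$.}
\end{equation}
\end{theorem}

\begin{remark}
A curve satisfying Wang's hypotheses has a quadratic twist with good reduction outside $2$. By Ogg's classification \cite{Ogg}, its $j$-invariant is $128$ or $10976$. These are the invariants of the curve with $a=b=1$ and of its $2$-isogenous curve. Twists and isogenies change $\pi_E(x,K)$ by $O(1)$, so \eqref{eq:main} holds for all these curves and all $K$.
\end{remark}

For a general curve we exhibit one field that occurs infinitely often, outside a small set of exceptions.

\begin{theorem}\label{thm:most}
Let $E/\Q$ be a non-CM elliptic curve.
\begin{enumerate}
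\item If $\Delta_E<0$, then \eqref{eq:main} holds for $K=\Q(\sqrt{\Delta_E})$.
\item If $\Delta_E>0$, then \eqref{eq:main} holds for $K=\Q(\sqrt{-3})$, provided that $2$ is unramified in $\Q(\sqrt{\Delta_E})$ or that $j_E$ is not a cube in $\Q_3$.
\end{enumerate}
These cases cover more than $96\%$ of all elliptic curves over $\Q$, ordered by naive height.
\end{theorem}

The second alternative in Wang's theorem needs no hypothesis on $E$ or $K$, and it holds in a quantitative form at every large $x$.

\begin{theorem}\label{thm:ss}
For every non-CM elliptic curve $E/\Q$, every imaginary quadratic field $K$, and all $x\ge x_0(E,K)$,
\[
\piss_E(x,K)\ge\exp\left(\frac{\log\log x}{400\log\log\log x}\right).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:ss} uses one result from a recent preprint \cite{OpenAI}: no Dirichlet $L$-function vanishes in the half-plane $\Re s>7/8$. It enters only in Lemma \ref{lem:sieve}. Theorems \ref{thm:all} and \ref{thm:most} do not depend on it.
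\end{remark}

Elkies \cite{Elkies87} proved that $E$ has infinitely many supersingular primes. With no splitting condition, their number up to $x$ is $\gg\log\log x$ under GRH, by work of Elkies and Murty (see \cite{Elkies91}). Unconditionally it is at least $(\log\log\log x)^{1-o(1)}$, by Fouvry and Murty \cite{FM}. Charles \cite{Charles} proved that $\pi_E(x,K)+\piss_E(x,K)$ tends to infinity. David, Fu and Wang \cite{DFW} recently bounded this sum below by $(\log\log x)^\eta$ for each $\eta<1/2$. These last two results hold over all number fields, but they do not separate the two kinds of primes. The bound in Theorem \ref{thm:ss} exceeds every power of $\log\log x$. Wang \cite{Wang} obtains a power of $\log x$ in the supersingular alternative, but only for infinitely many $x$ and under a $p$-adic approximation conjecture.

Here are the ideas of the proofs. The primes we count divide values $P_D(j_E)$ of Hilbert class polynomials. To isolate the ordinary ones, we look for a cover of the $j$-line on which $E$ lifts to a rational point, while many CM points lift to points whose field of definition contains $K$. If $p$ is inert in $K$, such a lift is not defined over $\Q_p$. It therefore cannot be $p$-adically close to $E$ unless a second CM point is equally close. A packing argument shows that such double approximations account for a negligible part of the height of the CM points, so the rest comes from split primes. The covers come from Weber's class invariants (see \cite[\S12]{Cox}) and from $E[2]$. Their effect resembles that of the Aurifeuillian identities in Schinzel's work on primitive divisors \cite{Schinzel}. For example,
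\[
P_{-8}(128)=-(40^2+2\cdot56^2),\qquad P_{-28}(128)=-(40^2+7\cdot1539^2).
\]
The comparison of a global height with local terms, after discarding a few very good approximations, follows \cite{Charles}; see also \cite{DFW,Wang}. The use of commutators to separate CM points is in the spirit of Gross--Zagier \cite{GZ} and Kaneko \cite{Kaneko}.

For Theorem \ref{thm:ss} we use Elkies's reciprocity argument, with two variable primes in the discriminant as in \cite{Elkies89}. By genus theory, each further prime factor of the discriminant imposes a quadratic condition on the supersingular prime produced (compare \cite{Morton}). Hence $k$ given primes can be excluded using only $O(\log k)$ small factors. A lattice point count shows that each remaining prime arises from few discriminants.

\begin{remark}
We do not prove that $\pi_E(x,K)\to\infty$ for every pair $(E,K)$. The pairs we reach are listed in Proposition \ref{prop:cases}, and we know no suitable cover for a general pair outside that list.
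\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects facts on complex multiplication. Section \ref{sec:singular} contains the local estimates. Theorems \ref{thm:all} and \ref{thm:most} are proved in Section \ref{sec:ord}, and Theorem \ref{thm:ss} in Section \ref{sec:ss}.

\subsection*{List of notation and conventions}
\begin{enumerate}
\item For a discriminant $D<0$, let $\cO_D\subset\C$ be the order of discriminant $D$ and $h(D)$ its class number. The real number $j_D:=j(\C/\cO_D)$ has minimal polynomial $P_D$, and $H_D:=\Q(\sqrt D,j_D)$ is the ring class field.
\item We regard $\overline{\Q}$ as a subfield of $\C$ and of each $\overline{\Q}_p$, with $v_p(p)=1$ and $|p|_p=1/p$. The absolute logarithmic height is $\hh$, the numerator of $r\in\Q$ is $\Num(r)$, and $(\cdot,\cdot)_p$ is the Hilbert symbol.
\item $S_0$ is the set of primes dividing $42\,d\,N_E\Num(j_E)\Num(j_E-1728)$.
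\item Constants may depend on $E$ and $K$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Ring class fields and reductions}
We use the following standard facts; see \cite[\S\S7--11]{Cox} and \cite[Chapter 13]{Lang}.
\begin{enumerate}
\item[(C1)] $H_D/\Q$ is Galois and unramified outside $D$, and $H_D\cap\R=\Q(j_D)$ has index $2$ in $H_D$. A prime $p\nmid D$ that is inert in $\Q(\sqrt D)$ splits completely in $H_D/\Q(\sqrt D)$.
\item[(C2)] If $D<-4$ and $\ell$ is prime, then $[H_{\ell^2D}:H_D]=\ell-\leg D\ell$. Also $\varphi(f)\ll h(f^2d)\ll f^2/\varphi(f)$.
\item[(C3)] Let $L/K$ be finite abelian, with $L/\Q$ Galois and complex conjugation acting on $\Gal(L/K)$ by inversion. Then $L$ lies in a ring class field of $K$. It lies in $H_{f^2d}$ exactly when the Artin map of $L/K$ kills $(\cO_{f^2d}\otimes\Z_q)^\times$ for every prime $q$. Hence there is an integer $c(L)\ge1$ such that
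\[
L\subseteq H_{f^2d}\iff c(L)\mid f,
\]
and $q\mid c(L)$ if and only if $L/K$ ramifies above $q$.
\item[(C4)] (Deuring) Let $p\nmid N_E$, and suppose $v_p(j-j_E)>0$ for a root $j$ of $P_D$. If $p$ splits in $\Q(\sqrt D)$, then $E_p$ is ordinary with Frobenius field $\Q(\sqrt D)$. Otherwise $E_p$ is supersingular.
\end{enumerate}

We have $\hh(j_D)\ge\frac{3}{\sqrt5}\log|D|-9.79$ by \cite[Proposition 4.3]{BHK}. An isogeny of degree $f$ changes the height of the $j$-invariant by at most $12\log f+O(1)$ \cite[Theorem 1.1]{Pazuki}. Thus
\begin{equation}\label{eq:height}
\hh(j_{f^2d})\asymp\log f\qquad\text{for large $f$.}
\end{equation}
For arbitrary $D$ we use the bound (see \cite[Lemma 5]{FM} and \cite[Lemma 2.3]{Wang})
\begin{equation}\label{eq:size}
\log|\Num(P_D(j_E))|\ll|D|^{1/2}(\log|D|)^2.
\end{equation}
We also need the curve
\begin{equation}\label{eq:family}
\cE_J: y^2+xy=x^3-\frac{36}{J-1728}x-\frac1{J-1728},
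\end{equation}
which has invariant $J$ and discriminant $J^2/(J-1728)^3$.

\subsection{Class invariants}
The next lemma restates classical properties of Weber's functions $\sqrt{j-1728}$ and $j^{1/3}$.

\begin{lemma}\label{lem:weber}
Let $D<-4$.
\begin{enumerate}
\item If $D$ is odd, then $j_D-1728$ is negative and is a square in $H_D$.
\item If $D$ is even, then $j_D-1728$ is positive and $H_D(\sqrt{j_D-1728})=H_{4D}$.
\item If $D=-3f^2$, then $H_D(j_D^{1/3})=H_{9D}$, and $j_{m^2D}/j_D^m$ is a cube in $H_{m^2D}$ for every $m\ge1$ prime to $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The signs follow from $j_D=j((1+\sqrt D)/2)$ for odd $D$ and $j_D=j(\sqrt D/2)$ for even $D$. Let $A/\Q(j_D)$ have invariant $j_D$. Then $j_D-1728=c_6^2/\Delta_A$ and $j_D=c_4^3/\Delta_A$. For a prime $\ell$, the group $G_\ell=\Gal(H_D(A[\ell])/H_D)$ embeds in $(\cO_D/\ell)^\times$. Moreover $H_{\ell^2D}\subseteq H_D(A[\ell])$, because $\C/\cO_{\ell^2D}$ is $\ell$-isogenous to $A$.

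The group $G_2$ acts on $\sqrt{\Delta_A}$ by the sign of its action on the points of order $2$. If $D$ is odd, then $(\cO_D/2)^\times$ has odd order, which gives (1). If $D$ is even, then $(\cO_D/2)^\times$ has order $2=[H_{4D}:H_D]$, which gives (2).

In (3), the group $(\cO_D/3)^\times$ is cyclic of order $6$ and $[H_{9D}:H_D]=3$. The cube roots of $\Delta_A$ lie in $H_D(A[3])$, and $\Delta_A$ is a cube in $H_D$ exactly when $3\nmid\#G_3$ \cite[\S5.3]{Serre72}. This proves the first claim.

Now let $\ell\ne3$ be prime. The kernel of $\C/\cO_{\ell^2D}\to\C/\cO_D$ is an $\cO_{\ell^2D}$-module, so this isogeny can be defined over $H_{\ell^2D}$. For an $\ell$-isogeny $A'\to A''$ over a field of characteristic $0$, the ratio $\Delta_{A'}^\ell/\Delta_{A''}$ is a cube in that field \cite[Theorem 1.1]{DD}. Since $\ell^2\equiv1\pmod3$, it follows that $j_{\ell^2D}/j_D^\ell$ is a cube in $H_{\ell^2D}$. Induction on the number of prime factors of $m$ finishes the proof.
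\end{proof}

\section{Singular moduli}\label{sec:singular}

For $F\ge2$, let $\cJ(F)$ be the set of roots of the polynomials $P_{f^2d}$ with $1\le f\le F$. By (C2), $\#\cJ(F)\ll F^2$. We bound the number of these points in a small disc around $j_E$.

\subsection{Non-archimedean estimates}

\begin{lemma}\label{lem:packing}
There is a constant $C=C(K)$ with the following property. For each prime $p$ there is $c_p\ge0$, with $c_p=0$ if $p\notin S_0$, such that for all $F$ and all real $\rho>1/(p-1)$,
\[
\#\{j\in\cJ(F): v_p(j-j_E)\ge\rho+c_p\}\le\max\{1,\,CF^2p^{-\lceil\rho\rceil}\}.
\]
\end{lemma}

\begin{proof}
Singular moduli are integral, so we may assume $v_p(j_E)\ge0$. We work over the ring of integers $W$ of a finite extension of $\Q_p$, enlarged when necessary. Let $W_\rho$ be its quotient by the elements of valuation at least $\rho$.

Choose a change of variables taking $\cE_{j_E}$ to an equation with good reduction over $W$, and apply it to the whole family \eqref{eq:family}. The new coefficients are rational functions of $J$, regular at $j_E$. So there is $c_p$ such that $v_p(j-j_E)\ge\rho+c_p$ makes the equation $A_j$ at $J=j$ integral, with the same reduction $\cE/W_\rho$ as the equation at $j_E$. If $p\notin S_0$, no change of variables is needed and $c_p=0$ works.

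Fix $A_0/W$ with CM by $\cO_d$. An invertible $\cO_{f^2d}$-ideal has index $f$ in the $\cO_d$-ideal that it generates, and $\cO_d$ has finitely many ideal classes. Hence for each $j$ being counted there is an isogeny $\psi_j:A_0\to A_j$ of degree at most $C_1F$, where $C_1=C_1(K)$. Let $\phi_j\in\Hom_{W_\rho}(A_0,\cE)$ be its reduction. By rigidity, this group embeds in
\[
V=\Hom_{\overline{\F}_p}(A_0,\cE)\otimes\Q .
\]
This is a right $K$-vector space of dimension at most $2$, on which the degree is a positive definite Hermitian form.

We claim that distinct $j,j'$ give distinct $K$-lines. Suppose $m\phi_j=\phi_{j'}\alpha$ with $m\ge1$ and $\alpha\in\cO_d$. Then $\xi=\psi_{j'}\alpha\hat\psi_j:A_j\to A_{j'}$ reduces over $W_\rho$ to multiplication by $N=m\deg\psi_j$. Thus $\deg\xi=N^2$, and $\xi$ maps $A_j[N]$ to torsion points that vanish over $W_\rho$. A nonzero torsion point of the formal group has valuation at most $1/(p-1)<\rho$ \cite[Theorem IV.6.1]{Silverman}. Hence $\ker\xi=A_j[N]$ and $j=j'$, as claimed.

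Suppose now that at least two points $j\ne j'$ are counted. Then $\dim_KV=2$, and $\End_{\overline{\F}_p}(A_0)\otimes\Q=K\oplus K^\perp$ is a quaternion algebra. Decompose $\beta=\hat\phi_j\phi_{j'}$ as $\beta_++\beta_-$ accordingly. The Hermitian product of $\phi_j$ and $\phi_{j'}$ is $\beta_+$. So if $\theta$ is the angle between the complex lines they span in $V\otimes\R\simeq\C^2$, then
\[
\deg\beta_-=\deg\phi_j\,\deg\phi_{j'}\,\sin^2\theta>0.
\]
The commutator $\sqrt d\,\beta-\beta\sqrt d=2\sqrt d\,\beta_-$ lies in $\End_{W_\rho}(A_0)$, and its square is the integer $-4|d|\deg\beta_-$. The action on the Lie algebra is a ring homomorphism $\End_{W_\rho}(A_0)\to W_\rho$, and it kills commutators. Hence $p^{\lceil\rho\rceil}$ divides this nonzero integer, and
\[
1\ge\sin^2\theta\ge\eta^2:=\frac{p^{\lceil\rho\rceil}}{4|d|C_1^2F^2}.
\]
An $\eta$-separated subset of the sphere $\mathbb{P}^1(\C)$ has $O(\eta^{-2})$ elements, which proves the lemma.
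\end{proof}

\subsection{Archimedean estimates}

\begin{lemma}\label{lem:arch}
There is a constant $C'$ such that for all $F$ and all $0<r\le1$,
\[
\#\{j\in\cJ(F):|j-j_E|\le r\}\le\max\{1,C'F^2r^2\}.
\]
\end{lemma}

\begin{proof}
Since $\#\cJ(F)\ll F^2$, we may assume that $r$ is small in terms of $E$. Write $j_E=j(\tau_E)$. As $j_E\ne0,1728$, each point counted is $j(\tau)$ with $|\tau-\tau_E|\ll r$. Here $\tau=(-b+f\sqrt d)/(2a)$ for integers with $b^2-4ac=f^2d$ and $f\le F$. Also $a\ll F$, because $\Im\tau\gg1$. For two distinct such points,
\[
2aa'|\tau-\tau'|^2=2ac'+2a'c-bb'+ff'd
\]
is a positive integer. So $|\tau-\tau'|\gg1/F$, and the bound follows.
\end{proof}

\subsection{Removing the closest point}
For a place $v$ of $\Q$, put $\lambda_v(j)=\log^+|j-j_E|_v^{-1}$. For $j\in\cJ(F)$, set $\lambda_v^*(j)=0$ if $j$ is the \emph{unique} point at which $\lambda_v$ attains its maximum on $\cJ(F)$. Otherwise set $\lambda_v^*(j)=\lambda_v(j)$.

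\begin{proposition}\label{prop:local}
We have $\sum_v\sum_{j\in\cJ(F)}\lambda_v^*(j)=o(F^2\log F)$ as $F\to\infty$.
\end{proposition}

\begin{proof}
The inner sum equals $\int_0^\infty\#\{j:\lambda_v^*(j)\ge s\}\,ds$. The integrand is always $O(F^2)$, and it vanishes whenever at most one $j$ has $\lambda_v(j)\ge s$. By Lemmas \ref{lem:packing} and \ref{lem:arch}, each $v\in S_0\cup\{\infty\}$ therefore contributes $O(F^2)$. Uniformly for $p\notin S_0$, the contribution is
\[
\ll F^2\log p\,\Bigl(\frac1{p-1}+\sum_{k\ge1}p^{-k}\Bigr)\ll\frac{F^2\log p}{p}.
\]
If moreover $p>\max\{C,|d|\}F^2$, then all $v_p(j-j_E)$ are integers by (C1). At most one of them is positive, by Lemma \ref{lem:packing} with $\rho=1$. Such $p$ contribute nothing.

By (C4), a prime $p\notin S_0$ contributes only if it is supersingular or has Frobenius field $K$. These primes have density zero \cite{Serre81,CFM}. By partial summation, the sum of $(\log p)/p$ over those with $p\ll F^2$ is $o(\log F)$.
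\end{proof}

\section{The lower bound for ordinary primes}\label{sec:ord}

\subsection{A criterion}
Let $R\in\Q(T)$ be nonconstant, and suppose that $R(t_E)=j_E$ for a point $t_E\in\mathbb{P}^1(\Q)$ at which $R$ is unramified. Call $f\ge1$ \emph{admissible for $R$} if there is $t_f\in\overline{\Q}$ with
\[
R(t_f)=j_{f^2d}\qquad\text{and}\qquad K\subseteq\Q(t_f).
\]

\begin{proposition}\label{prop:criterion}
If the integers admissible for $R$ have positive lower density, then \eqref{eq:main} holds.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $R$. After a M\"obius transformation over $\Q$, assume $t_E=0$. Write $R(T)-j_E=\gamma T\,G_1(T)/G_2(T)$ with $\gamma\in\Q^\times$ and $G_i\in1+T\Q[T]$. Let $S\supseteq S_0\cup\{\infty\}$ be a finite set of places outside which $\gamma$ is a unit and the $G_i$ are integral. For $p\notin S$, the map $R$ is an isometry on the disc $|t|_p<1$. Hence, away from the zero $t=0$ and the poles of $R$,
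\begin{equation}\label{eq:compare}
\log^+|t|_v^{-1}\le\lambda_v(R(t))+O(1),
\end{equation}
with no error term if $v\notin S$.

The function $f/\varphi(f)$ has bounded mean. So for large $F$ there is a set $\mathcal A$ of $\gg F$ admissible integers $f\le F$, all with $f\gg F$ and $f/\varphi(f)\ll1$. For each $v\in S$, discard the conductor of one point of $\cJ(F)$ at which $\lambda_v$ is maximal. For $f\in\mathcal A$, fact (C2), the estimate \eqref{eq:height}, and the inequality $\hh(R(t))\le(\deg R)\hh(t)+O(1)$ give
\[
h(f^2d)\asymp F,\qquad \hh(t_f)\gg\log F.
\]

Say that a prime $p\notin S$ \emph{belongs to} $f\in\mathcal A$ if $t_f$ has a conjugate $t$ over $\Q$ such that $|t|_p<1$ and $R(t)$ is the unique maximum point of $\lambda_p$ on $\cJ(F)$. A prime belongs to at most one $f$.

Suppose that $p$ belongs to $f$, and let $t'$ be a conjugate of $t$ over $\Q_p$. Then $|t'|_p=|t|_p$, so $R(t')$ also maximizes $\lambda_p$. Uniqueness gives $R(t')=R(t)$, and the isometry gives $t'=t$. Thus $t\in\Q_p$. Since $K\subseteq\Q(t)$, the prime $p$ splits in $K$, and by (C4) its Frobenius field is $K$. Moreover $v_p(R(t)-j_E)\ge1$, so
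\begin{equation}\label{eq:psize}
\log p\le h(f^2d)\,\hh(j_{f^2d}-j_E)\ll F\log F.
\end{equation}

Suppose next that no prime belongs to $f\in\mathcal A$. Then \eqref{eq:compare} holds with $\lambda_v^*$ in place of $\lambda_v$, for every $v$ and every conjugate $t$ of $t_f$. The map $R$ sends these conjugates onto the roots of $P_{f^2d}$, with fibres of equal size. Averaging over $t$ and summing over $v$, we obtain
\[
\log F\ll\hh(t_f)=\hh(1/t_f)\le\frac1{h(f^2d)}\sum_v\ \sum_{P_{f^2d}(j)=0}\lambda_v^*(j)+O(1).
\]
So $f$ contributes $\gg F\log F$ to the sum in Proposition \ref{prop:local}. There are therefore only $o(F)$ such $f$.

We have found $\gg F$ distinct primes with Frobenius field $K$ that satisfy \eqref{eq:psize}. Take $F$ to be a small constant multiple of $\log x/\log\log x$.
\end{proof}

\subsection{Construction of the covers}

\begin{proposition}\label{prop:cases}
Let $E/\Q$ be non-CM. Then \eqref{eq:main} holds in each of the following cases.
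\begin{enumerate}
\item[(a)] $\Delta_E>0$, $d$ is odd, and $2$ is unramified in $\Q(\sqrt{\Delta_E})$.
\item[(b)] $\Delta_E<0$, and $K(\sqrt{\Delta_E})/K$ ramifies above $2$.
\item[(c)] $d\equiv4\pmod8$, and $j_E=(u+16)^3/u$ for a rational $u<0$ with $v_2(u)$ odd.
\item[(d)] $K=\Q(\sqrt{\Delta_E})$.
\item[(e)] $K=\Q(\sqrt{-3})$, and $j_E$ is not a cube in $\Q_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we give $R$ and an arithmetic progression of admissible integers, and apply Proposition \ref{prop:criterion}. Except in (d), we take $t_E=1$; the map $R$ is unramified there because $j_E\ne0,1728$. Write $D=f^2d$. By (C1), $f$ is admissible as soon as $R(t)=j_D$ has a non-real solution $t\in H_D$, for then $\Q(t)=H_D$. Recall that $(j_E-1728)/\Delta_E$ is a rational square.

(a) Take $R(T)=1728+(j_E-1728)T^2$. The integer $c=c(K(\sqrt{\Delta_E}))$ is odd. Let $f>1$ be an odd multiple of $c$. By Lemma \ref{lem:weber}(1), the ratio $(j_D-1728)/(j_E-1728)$ is negative and is a square in $H_D$. So $f$ is admissible.

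(b) Take the same $R$. Now $c=c(K(\sqrt{\Delta_E}))$ is even. Let $f=cm/2$ with $m\ge3$ odd. Then $\sqrt{\Delta_E}\in H_{4D}\setminus H_D$, so $[H_{4D}:H_D]$ is even. By (C2), $D$ is even and $H_{4D}=H_D(\sqrt{\Delta_E})$. By Lemma \ref{lem:weber}(2), the same ratio is again negative and a square in $H_D$.

(c) Take $R(T)=(uT^2+16)^3/(uT^2)$, and let $c=c(K(\sqrt u))$. The element $1+\sqrt d\in\cO_{4d}$ has norm $1-d\equiv5\pmod8$, and $(u,1-d)_2=-1$ because $v_2(u)$ is odd. Hence $4\mid c$ by (C3). Let $f=cm/4$ with $m\ge3$ odd. Then $D$ is even and $H_{4D}(\sqrt u)=H_{16D}$.

The kernel of $\C/\cO_{4D}\to\C/\cO_D$ is the only $\cO_{4D}$-stable subgroup of order $2$. So this isogeny defines a point of $X_0(2)$ over $\Q(j_{4D})$. In the standard coordinate on $X_0(2)$, it is a number $w\in\Q(j_{4D})$ with
\[
j_{4D}=\frac{(w+16)^3}{w},\qquad j_D=\frac{(w+256)^3}{w^2}.
\]
These formulas give
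\[
(j_{4D}-1728)(j_D-1728)=\frac{(w+64)^2(w-8)^2(w-512)^2}{w^3}.
\]
Lemma \ref{lem:weber}(2), applied to $D$ and to $4D$, shows that $w>0$ and $H_{4D}(\sqrt w)=H_{16D}$. Thus $w/u$ is negative and is a square in $H_{4D}$. So $2f$ is admissible.

(d) Let $X_E(2)$ be the twist of $X(2)$ parametrizing curves $A$ with an isomorphism $\iota:A[2]\to E[2]$; see \cite{RS}. It has genus $0$, and its map to the $j$-line is unramified away from $0,1728,\infty$. Its fibre over $j(A)\ne0,1728$ is the set of isomorphisms $\iota$, compatibly with the Galois action. The pair $(E,\mathrm{id})$ is a rational point $t_E$. Hence $X_E(2)\simeq\mathbb{P}^1_\Q$, and we let $R$ be the map to the $j$-line.

The field $L=\Q(E[2])$ is either $K$ or an $S_3$-extension of $\Q$ containing $K$, so (C3) applies. Let $f$ be a multiple of $2c(L)$, and let $A/\Q(j_D)$ have invariant $j_D$. As $D$ is even, $A$ has a unique $\cO_D$-stable subgroup $\{0,P\}$ of order $2$, and $P$ is rational over $\Q(j_D)$. As $\Delta_E<0$, there is a non-real point $Q\in E[2]$, and it is defined over $L\subseteq H_D$. Choose $\iota$ with $\iota(P)=Q$, and let $t$ be the point $(A,\iota)$. An automorphism of $\overline{\Q}$ fixing $t$ fixes $j_D$, hence $P$, hence $Q$. So $\Q(t)\supseteq\Q(j_D,Q)=H_D$, and $f$ is admissible.

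(e) Take $R(T)=j_ET^3$. The cubic extension $\Q_3(j_E^{1/3})/\Q_3$ is not Galois, so it is totally ramified. Hence $3$ divides $c=c(K(j_E^{1/3}))$. Put $f_0=2c/3$ and $D_0=-3f_0^2$. By (C2), (C3) and Lemma \ref{lem:weber}(3),
\[
H_{D_0}(j_E^{1/3})=H_{9D_0}=H_{D_0}(j_{D_0}^{1/3}).
\]
By Kummer theory, $j_{D_0}/j_E^{e}$ is a cube in $H_{D_0}$ for some $e\in\{1,2\}$. Let $f=f_0m$ with $m\equiv e\pmod3$. Modulo cubes in $H_D$, Lemma \ref{lem:weber}(3) gives $j_D\equiv j_{D_0}^m\equiv j_E^{em}\equiv j_E$. So all three cube roots of $j_D/j_E$ lie in $H_D$, and two of them are non-real. Thus $f$ is admissible.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:all} and \ref{thm:most}}

\begin{proof}[Proof of Theorem \ref{thm:all}]
A direct calculation gives
\[
\Delta_E=256\,b^2(a^2-2b),\qquad j_E=\frac{(u+16)^3}{u},\qquad u=\frac{32(a^2-2b)}{b}.
\]
Thus $u<0$, $v_2(u)=5$ and $v_2(j_E)=7$. None of the thirteen rational singular moduli has $2$-adic valuation $7$, so $E$ is non-CM.

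If $d\equiv4\pmod8$, apply Proposition \ref{prop:cases}(c). Otherwise note that $a^2-2b$ is negative and congruent to $3$ modulo $4$. If $d$ is odd, then $2$ ramifies in $\Q(\sqrt{\Delta_E})$ but not in $K$. If $8\mid d$, then $2$ ramifies in all three quadratic subfields of $K(\sqrt{\Delta_E})$. In both cases $K(\sqrt{\Delta_E})/K$ ramifies above $2$, and Proposition \ref{prop:cases}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:most}]
Part (1) is case (d) of Proposition \ref{prop:cases}, and part (2) follows from cases (a) and (e).

For the density, order the curves $y^2=x^3+ax+b$ by $\max\{4|a|^3,27b^2\}$, where $a,b\in\Z$ and no prime has both $q^4\mid a$ and $q^6\mid b$. CM curves have density zero. Put $w=-(4a^3+27b^2)=\Delta_E/16$. The remaining exceptions satisfy three conditions: $w>0$, the extension $\Q_2(\sqrt w)/\Q_2$ is ramified, and $16w$ is a cube in $\Q_3$. These local conditions have boundaries of measure zero and are invariant under $(a,b)\mapsto(q^4a,q^6b)$. So the density of exceptions is the product of the three local measures.

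The real condition has relative area $1/5$. Let $\mu$ be the measure of the $2$-adic condition. Outside the four sets below, $w$ is a power of $4$ times an element of $1+4\Z_2$, and the condition fails.
\begin{center}
\begin{tabular}{l|c|l|c}
Set & Measure & Behaviour of $w$ & Proportion ramified\\\hline
$a$ odd, $4\mid b$ & $1/8$ & $w/4$ uniform in $\Z_2^\times$ & $1/2$\\
$a$ odd, $v_2(b)=1$ & $1/8$ & $w/8$ uniform in $\Z_2$ & $5/6$\\
$v_2(a)=1$, $4\mid b$ & $1/16$ & $w/16\equiv2,3\pmod4$ & $1$\\
$4\mid a$, $8\mid b$ & $1/32$ & $w(a,b)=64\,w(a/4,b/8)$ & $\mu$
\end{tabular}
\end{center}
Hence $\mu=11/48+\mu/32$, that is, $\mu=22/93$.

At $3$, consider the set where $a=3a_1$ and $3\nmid b$, which has measure $2/9$. There $16w$ equals $(2a_1)^3+2b^2$ up to cubes, and this quantity is uniformly distributed in $\Z_3$. The cubes in $\Z_3$ have measure $3/13$. So the $3$-adic condition has measure at most $1-\frac29\cdot\frac{10}{13}=\frac{97}{117}$. Finally, $\frac15\cdot\frac{22}{93}\cdot\frac{97}{117}<0.04$.
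\end{proof}

\section{The lower bound for supersingular primes}\label{sec:ss}

\subsection{Set up}
Fix a prime $q_0\equiv1\pmod4$ with $q_0\equiv-1\pmod p$ for all odd $p\in S_0$. Let $n_0$ be the product of $q_0$ and the odd primes in $S_0$. Call a squarefree positive multiple $n$ of $n_0$ \emph{suitable} if every prime factor of $n/n_0$ is congruent to $1$ modulo $4$ and $P_{-32n}(j_E)<0$.

\begin{lemma}\label{lem:sign}
There is a nonempty bounded open interval $I\subset(1,\infty)$, depending only on $E$, with the following property. If $n'$ is odd and squarefree, and $\ell$ is an odd prime with $\ell/n'\in I$, then $P_{-32n'\ell}(j_E)<0$.
\end{lemma}

\begin{proof}
Put $n=n'\ell$. The real numbers above $1728$ are the values $j(iy)$ with $y>1$, and those below $1728$ are the values $j((1+iy)/2)$ with $y>1$. In both cases $|j-1728|$ increases with $y$. The CM points are those with $y^2=a/b$ for coprime integers $a>b\ge1$. The point $iy$ has discriminant $-4ab$. The point $(1+iy)/2$ has discriminant $-16ab$ if $a+b$ is odd, and discriminant not divisible by $8$ otherwise.

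So the real roots of $P_{-32n}$ above $1728$ correspond to coprime factorizations $ab=8n$ with $a>b$, and those below to $ab=2n$. There is an even number of each, whence $P_{-32n}(1728)>0$.

Let $y_E>1$ be the parameter of $j_E$. Put $\kappa=8$ if $j_E>1728$ and $\kappa=2$ otherwise, and take
\[
I=\bigl(\kappa\max\{1,y_E^2/4\},\ \kappa y_E^2\bigr).
\]
If $ab=\kappa n$ and $a>b$, then $\ell\mid a$ because $\ell>\kappa n'$. Writing $a=\ell e$, we have $a/b=e^2\ell/(\kappa n')$. This is less than $y_E^2$ exactly when $e=1$. So exactly one root lies between $1728$ and $j_E$.
\end{proof}

\begin{lemma}\label{lem:recip}
For each suitable $n$ there is a prime $p=p(n)\in\Pss(E,K)$, not dividing $2n$, such that $v_p(P_{-32n}(j_E))$ is positive and odd, and $\leg{-m}{p}=-1$ for every positive $m\mid2n$.
\end{lemma}

\begin{proof}
Put $D=-32n$ and $N=P_D(j_E)$, the norm of $j_E-j_D$ from $\Q(j_D)$ to $\Q$. By genus theory \cite[\S\S3, 6]{Cox}, $H_D$ contains $i$, $\sqrt2$, and $\sqrt q$ for every prime $q\mid n$. So for each positive $m\mid2n$ we have $\sqrt m\in\Q(j_D)$, and $N$ is a norm from $\Q(\sqrt m)$.

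Since $N<0$, Hilbert reciprocity gives a prime $p$ with $(-1,N)_p=-1$. Hence
\[
(-m,N)_p=-1\qquad\text{for all positive } m\mid 2n.
\]
In particular no such $-m$ is a square in $\Q_p$. Taking $m=7$, $m=q_0$ and $m=1$ shows in turn that $p\ne2$, that $p\notin S_0$, and that $p\equiv3\pmod4$. Thus $p\nmid2n$, and $(-m,N)_p=\leg{-m}p^{v_p(N)}$. This gives the assertions on the Legendre symbols and on $v_p(N)$, which is nonnegative as $p\nmid N_E$. Both $K$ and $\Q(\sqrt D)$ have the form $\Q(\sqrt{-m})$ with $m\mid2n$. So $p$ is inert in both, and it is supersingular by (C4).
\end{proof}

We fix one choice of $p(n)$ for each suitable $n$.

\subsection{Quantitative bounds}
The next lemma shows that a large prime is $p(n)$ for few $n$. Here $\omega(M)$ is the number of prime factors of $M$.

\begin{lemma}\label{lem:count}
Let $M$ be odd and squarefree, let $p$ be prime, and let $X\ge1$. The number of suitable $n\le X$ with $M\mid n$ and $p(n)=p$ is
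\[
\ll2^{\omega(M)}\Bigl(1+\frac X{M\sqrt p}\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume that such an $n$ exists, so that $p\notin S_0$ and $p\nmid M$. Let $\cO$ be the geometric endomorphism ring of the reduction of $\cE_{j_E}$ modulo $p$, with the quadratic form $\deg$. It is a maximal order in the quaternion algebra ramified at $p$ and $\infty$, and the Frobenius $\pi\in\cO$ satisfies $\pi^2=-p$. The lattice
\[
\Lambda=\{\alpha\in\cO:\pi\alpha=-\alpha\pi\}
\]
is the orthogonal complement of $\Z[\pi]$ and has rank $2$. If $\beta,\gamma$ is a basis of $\Lambda$, then $\deg(\beta\gamma-\gamma\beta)=4\operatorname{covol}(\Lambda)^2$. A commutator kills the invariant differential, so it is inseparable. Hence $\operatorname{covol}(\Lambda)\ge\sqrt p/2$.

Let $n$ be one of the integers counted, and put $D=-32n$. By (C1), all roots of $P_D$ lie in the unramified quadratic extension $\Q_p(\sqrt D)$. Those outside $\Q_p$ come in conjugate pairs and contribute an even amount to $v_p(P_D(j_E))$. So some root $j\in\Z_p$ is congruent to $j_E$, and $\cE_j$ has the same reduction as $\cE_{j_E}$. The endomorphism $\sqrt D$ of $\cE_j$ is defined over $\Q_p(\sqrt D)$, and its Galois conjugate is $-\sqrt D$. Its reduction is therefore a vector $\alpha_n\in\Lambda$ of degree $32n$. As the integers $n$ are squarefree, these vectors are pairwise non-proportional.

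For a prime $q\mid M$, both $\cO\otimes\Z_q$ and $\Z_q[\pi]$ are unimodular, hence so is $\Lambda\otimes\Z_q$. Thus $\Lambda/q\Lambda$ has at most two isotropic lines. It follows that the $\alpha_n$ lie in a union of at most $2^{\omega(M)}$ sublattices of index $M$. In a plane lattice of covolume $\nu$, two non-proportional vectors of length at most $r$ make an angle whose sine is at least $\nu/r^2$. So there are $O(1+r^2/\nu)$ pairwise non-proportional such vectors. Take $r^2=32X$ and $\nu\ge M\sqrt p/2$.
\end{proof}

Small primes are excluded by the choice of $M$.

\begin{lemma}\label{lem:sieve}
Let $Z$ be sufficiently large, let $k\ge1$, and let $\mathcal T$ be a set of at most $k$ odd primes up to $Z$. There is a squarefree $M$ with $\omega(M)\le3\log k+1$ such that:
\begin{enumerate}
\item every prime $q\mid M$ satisfies $q\equiv1\pmod4$ and $n_0<q\le(\log Z)^{21}$;
\item for each $p\in\mathcal T$, some prime $q\mid M$ has $\leg{-q}p=1$.
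\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{OpenAI}, no Dirichlet $L$-function has a zero with real part greater than $7/8$. The explicit formula \cite[Chapters 19--20]{Davenport} then gives
\[
\sum_{q\le y}\chi(q)\log q\ll y^{7/8}(\log ry)^2
\]
for every nonprincipal character $\chi$ modulo $r$, where $q$ runs over primes. Put $y=(\log Z)^{20}$. Apply the estimate to $\leg{\cdot}p$ and to its product with the nontrivial character modulo $4$. Uniformly for odd $p\le Z$, a proportion $1/2+o(1)$ of the primes $q\equiv1\pmod4$ in $(y,2y]$ satisfy $\leg{-q}p=1$.

By averaging, given any nonempty subset of $\mathcal T$, one of these $q$ works for at least a third of its members. Choose primes successively in this way, each time for the members not yet treated. After $s$ steps at most $(2/3)^sk$ members remain, so $3\log k+1$ steps suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ss}]
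Let $x$ be large, and put $U=(\log x)^{1/3}$ and $k=1+\piss_E(x,K)$. Suppose that
\begin{equation}\label{eq:few}
\log k\le\frac{\log U}{100\log\log U}.
\end{equation}
Set $Z=(k\log U)^{10}$, so that $Z\le U$. Apply Lemma \ref{lem:sieve} to the set $\mathcal T$ of odd primes in $\Pss(E,K)$ up to $\min\{Z,x\}$. The resulting $M$ satisfies
\[
2^{\omega(M)}\le2k^3,\qquad\log M\le21(3\log k+1)\log\log U\le\log U.
\]

Consider the integers $n=n_0M\ell'\ell$, where $\ell',\ell\equiv1\pmod4$ are primes with $U<\ell'\le2U$ and $\ell/(n_0M\ell')\in I$. They are distinct, and they are suitable by Lemma \ref{lem:sign}. By the prime number theorem modulo $4$, there are $\gg MU^2/(\log U)^2$ of them. They all satisfy $n\le X$ for some $X\ll M^2U^2\le U^4$.

By \eqref{eq:size}, $\log p(n)\ll U^2(\log U)^2$, so $p(n)\le x$. By Lemmas \ref{lem:recip} and \ref{lem:sieve}(2), $p(n)\notin\mathcal T$, so $p(n)>Z$. Summing Lemma \ref{lem:count} over the fewer than $k$ possible values of $p(n)$ gives
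\[
\frac{MU^2}{(\log U)^2}\ll k^4\Bigl(1+\frac{MU^2}{\sqrt Z}\Bigr)\le k^4+\frac{MU^2}{(\log U)^5}.
\]
Since $k=U^{o(1)}$, this is impossible for large $x$. So \eqref{eq:few} fails, and
\[
\log k>\frac{\log\log x}{300\log\log\log x}.
\]
The theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHK} Y. Bilu, P. Habegger, and L. K\"uhne, \emph{No singular modulus is a unit}, Int. Math. Res. Not. (2020), no.~24, 10005--10041.

\bibitem{Charles} F. Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. \textbf{167} (2018), 2039--2072.

\bibitem{CFM} A. C. Cojocaru, E. Fouvry, and M. R. Murty, \emph{The square sieve and the Lang--Trotter conjecture}, Canad. J. Math. \textbf{57} (2005), 1155--1177.

\bibitem{Cox} D. A. Cox, \emph{Primes of the form $x^2+ny^2$}, Wiley, 1989.

\bibitem{Davenport} H. Davenport, \emph{Multiplicative number theory}, third ed., Springer, 2000.

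\bibitem{DFW} C. David, Y. Fu, and T. Wang, \emph{Lower bound for primes of isogenous reduction of elliptic curves}, arXiv:2612.09208 (2026).

\bibitem{DD} T. Dokchitser and V. Dokchitser, \emph{Local invariants of isogenous elliptic curves}, Trans. Amer. Math. Soc. \textbf{367} (2015), 4339--4358.

\bibitem{Elkies87} N. D. Elkies, \emph{The existence of infinitely many supersingular primes for every elliptic curve over $\Q$}, Invent. Math. \textbf{89} (1987), 561--567.

\bibitem{Elkies89} N. D. Elkies, \emph{Supersingular primes for elliptic curves over real number fields}, Compositio Math. \textbf{72} (1989), 165--172.

\bibitem{Elkies91} N. D. Elkies, \emph{Distribution of supersingular primes}, Ast\'erisque \textbf{198--200} (1991), 127--132.

\bibitem{FM} E. Fouvry and M. R. Murty, \emph{On the distribution of supersingular primes}, Canad. J. Math. \textbf{48} (1996), 81--104.

\bibitem{GZ} B. H. Gross and D. B. Zagier, \emph{On singular moduli}, J. reine angew. Math. \textbf{355} (1985), 191--220.

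\bibitem{Kaneko} M. Kaneko, \emph{Supersingular $j$-invariants as singular moduli mod $p$}, Osaka J. Math. \textbf{26} (1989), 849--855.

\bibitem{Lang} S. Lang, \emph{Elliptic functions}, second ed., Springer, 1987.

\bibitem{LT} S. Lang and H. Trotter, \emph{Frobenius distributions in $\mathrm{GL}_2$-extensions}, Lecture Notes in Math., vol. 504, Springer, 1976.

\bibitem{Morton} P. Morton, \emph{Genus theory and the factorization of class equations over $\F_p$}, arXiv:1409.0691 (2014).

\bibitem{Ogg} A. P. Ogg, \emph{Abelian curves of $2$-power conductor}, Proc. Cambridge Philos. Soc. \textbf{62} (1966), 143--148.

\bibitem{OpenAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, \url{https://github.com/openai/math}.

\bibitem{Pazuki} F. Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory \textbf{15} (2019), 569--584.

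\bibitem{RS} K. Rubin and A. Silverberg, \emph{Mod $2$ representations of elliptic curves}, Proc. Amer. Math. Soc. \textbf{129} (2001), 53--57.

\bibitem{Schinzel} A. Schinzel, \emph{On primitive prime factors of $a^n-b^n$}, Proc. Cambridge Philos. Soc. \textbf{58} (1962), 555--562.

\bibitem{Serre72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem{Serre81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem{Silverman} J. H. Silverman, \emph{The arithmetic of elliptic curves}, second ed., Springer, 2009.

\bibitem{Wang} T. Wang, \emph{Prescribed complex multiplication in reductions of elliptic curves}, arXiv:2608.17639 (2026).

\end{thebibliography}
\end{document}
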